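\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\begin{document}

\title{The Kodaira dimension of Hermitian modular fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the Hermitian modular variety of degree two over an imaginary quadratic field is of general type, with exactly twenty exceptions. Among these, eight are uniruled, six have Kodaira dimension zero and four have Kodaira dimension one. The upper bounds are proved by restricting Fourier--Jacobi coefficients to rational elliptic surfaces with two sections. \end{abstract}

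\maketitle

\section{Introduction}

Let $K$ be the imaginary quadratic field of discriminant $-D$. The Hermitian modular group $\mathrm{SU}(2,2;\mathcal{O}_K)$ acts by M\"obius transformations on the half-space $$\mathbf{H}_2 = \{Z \in \C^{2\times 2} : \; (Z - \overline{Z}^T)/2i \text{ is positive definite}\},$$ and the quotient $X_D = \mathrm{SU}(2,2;\mathcal{O}_K)\backslash \mathbf{H}_2$ is a quasi-projective fourfold. It is a moduli space of polarized abelian fourfolds of Weil type.

The most basic birational invariant of $X_D$ is the Kodaira dimension $\kappa(X_D)$ of a smooth projective model. Explicit information about these varieties is mostly confined to small $D$. Their graded rings of modular forms have been studied for $D=3,4,8$ (see Dern and Krieg \cite{DK1,DK2}) and $D=7,11$ (Williams \cite{W}). Wang and Williams \cite{WW} found free algebras of meromorphic forms, and hence rational finite quotients of $X_D$, for $D=4,7,8,11,15,19,20,24$. Forms of low weight are computed for more fields by Ibukiyama and Williams \cite{IW}. The general type theorems for orthogonal varieties \cite{GHS,Ma} and for unitary varieties \cite{HM1} require higher dimension; see also \cite{HM2} for tube domains of higher degree. To our knowledge it has been open which of the $X_D$ are of general type and which are uniruled.

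The usual way to prove general type is the low weight cusp form trick of Gritsenko, Hulek and Sankaran \cite{GHS}. In our situation it asks for a cusp form of weight less than four. It also asks for canonical singularities, which $X_D$ need not have. Upper bounds for $\kappa$ are a different matter. The uniruledness criterion of Gritsenko and Hulek \cite{GH} compares the weight of a reflective form with its multiplicity along the branch divisor, but $\mathbf{H}_2 \to X_D$ has no branch divisor if $D>4$. Thus the obstruction has to be found at the cusps.

In this note we find it in the leading Fourier--Jacobi coefficient of a pluricanonical form. This is a section of a line bundle on the threefold of elliptic curves with two points. That threefold is covered by rational curves which come from rational elliptic surfaces, and counting zeros on these curves bounds the order of vanishing of a modular form in terms of its weight. In the other direction we construct cusp forms of weight three from the three-square theorem, and we show that they vanish sufficiently at the non-canonical singularities. The two arguments cover complementary sets of discriminants. Put $$\mathcal{S} = \{3,4,7,8,11,15,19,20,23,24,31,35,39,40,47,55,56,71,95,119\}.$$

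\begin{thm}\label{T1} If $D \in \mathcal{S}$ then $X_D$ is not of general type. More precisely,
\begin{itemize}
\item[(i)] $X_D$ is uniruled for $D = 3,4,7,8,11,15,20,23$;
\item[(ii)] $\kappa(X_D)=0$ for $D = 19,24,31,35,39,47$;
\item[(iii)] $\kappa(X_D)=1$ for $D = 40,55,56,71$;
\item[(iv)] $\kappa(X_D) \in \{2,3\}$ for $D = 95,119$.
\end{itemize}
\end{thm}

\begin{thm}\label{T2} If $D \notin \mathcal{S}$ then $X_D$ is of general type. \end{thm}

This determines all $D$ for which $X_D$ is uniruled or of general type, and it determines $\kappa(X_D)$ for all but two fields. We do not decide between the two values in (iv). For $D \le 11$, where the rings of modular forms are available, we claim no novelty. The theorems are proved in sections 5 and 6.

\section{Notation}

Write $D = 4c-e$ with $e \in \{0,1\}$ and put $\omega = (e+\sqrt{-D})/2$. The norm form on $\mathcal{O}_K$ is $N(x+y\omega) = x^2+exy+cy^2$. We let $(\Lambda,N)$ be any lattice in the genus of $(\mathcal{O}_K,N)$, with bilinear form $\langle\,,\rangle$. Dual lattices carry a prime. With $U$ the hyperbolic plane, put $$M = U \oplus \Lambda(-1), \qquad L = U \oplus M.$$ The isometry class of $L$ does not depend on $\Lambda$ \cite{N}. We have $|L'/L| = D$, and $L$ is a maximal even lattice because $-D$ is fundamental. The group of elements of $\mathrm{SO}^+(L)$ that act trivially on $L'/L$ is denoted $\Gamma$.

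We abbreviate $\e(x) = e^{2\pi i x}$ and $q = \e(\tau)$. The Dedekind eta function is $\eta$, and the odd Jacobi theta function is $$\vartheta(z) = q^{1/8}\big(\e(z/2)-\e(-z/2)\big)\prod_{n \ge 1}(1-q^n)(1-q^n\e(z))(1-q^n\e(-z)).$$

\section{Hermitian modular forms of degree two}

By a theorem of Krieg, Raum and Wernz \cite{KRW}, the exceptional isogeny identifies $\mathrm{SU}(2,2;\mathcal{O}_K)/\{\pm 1\}$ with $\Gamma$, compatibly with the actions and the factors of automorphy. We work with $\Gamma$ throughout. Each choice of $\Lambda$ realizes $\mathbf{H}_2$ as the tube domain of points $Z = (\tau,z,w) \in M \otimes \C$ with $\mathrm{Im}\,\tau>0$ and $\mathrm{Im}\,\tau \cdot \mathrm{Im}\,w > N(\mathrm{Im}\,z)$. A modular form has a Fourier expansion $$G = \sum_{n,l \ge 0} \sum_{r \in \Lambda'} a(n,r,l)\, q^n \e(\langle r,z\rangle) s^l = \sum_{l \ge j} \phi_l(\tau,z)s^l, \qquad s = \e(w).$$ Here $\phi_l$ is a Jacobi form of index $lN$. If $\phi_j \ne 0$ then we call it the \textbf{leading coefficient} of $G$. Since $L$ is maximal, the Eichler criterion shows that there is only one zero-dimensional cusp. Every one-dimensional cusp is of the form $s=0$ for a suitable $\Lambda$.

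Let $\sigma = (\sigma_1,v,\sigma_2) \in M$ be nonzero with $\sigma_1,\sigma_2 \ge 0$ and $\sigma_1\sigma_2 \ge N(v)$. For $G \neq 0$ put $$\ord_\sigma G = \min\{n\sigma_1 + \langle r,v\rangle + l\sigma_2 : \; a(n,r,l) \ne 0\}.$$ The \textbf{order} of $G$ is the minimum of $\ord_\sigma G$ over all such $\sigma$. Thus the cusp forms are the forms of positive order.

Fix a smooth projective model $\widetilde{X}$ of $X_D$, with canonical class $\mathcal{K}$, which maps to the Baily--Borel compactification. For a suitable $k_0>0$ the forms of weight $k_0$ are the sections of a very ample line bundle on the latter. Let $\mathcal{L}$ be its pullback to $\widetilde{X}$.

\begin{lem}\label{sections} (i) Every nonzero section of $m\mathcal{K}+t\mathcal{L}$, where $m \ge 1$ and $t \in \Z$, is $G\,(dZ)^m$ for a modular form $G$ of weight $4m+tk_0$ and order at least $m$. \\
(ii) If $X_D$ is of general type then some nonzero form of weight $k$ and order $m \ge 1$ has $k<4m$. \\
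(iii) If $X_D$ is not uniruled then some nonzero form of weight $k$ and order $m \geq 1$ has $k<5m$. \end{lem}
\begin{proof} The pullback of the section to $\mathbf{H}_2$ is holomorphic, which gives $G$. A primitive $\sigma$ defines a toric boundary divisor of $\mathbf{H}_2/M$, along which $dZ$ has a simple pole and $G$ vanishes to order $\ord_\sigma G$. The map to $\widetilde{X}$ is defined at a general point of this divisor. There $\mathcal{L}$ is generated by any form of weight $k_0$ with nonzero constant term, and such a form has $\ord_\sigma = 0$. This proves (i).

If $\mathcal{K}$ is big then Kodaira's lemma provides a section with $t=-1$. If $\widetilde{X}$ is not uniruled then $\mathcal{K}$ is pseudoeffective by \cite{BDPP}. Since $\mathcal{L}$ is big, there are then sections with $t/m$ arbitrarily small. \end{proof}

For $m=1$ and $t=0$ the converse of (i) is a theorem of Freitag \cite{F}: if $G$ is a cusp form of weight four then $G\,dZ$ is holomorphic on $\widetilde{X}$.

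Our cusp forms will be lifts of \textbf{theta blocks} \cite{GSZ}. Let $k \in \{3,4\}$ and let $\ell_1,\dots,\ell_{12-k}$ be nonzero integral linear forms on $\Lambda$ with $\sum \ell_i^2 = 2N$. Then \begin{equation}\label{block} \phi = \eta^{3k-12}\prod_i \vartheta(\ell_i(z)) \end{equation} transforms as a Jacobi form of weight $k$, index $N$ and trivial character, and it is $O(q)$. It is holomorphic at infinity if $k=4$. For $k=3$ we use the fact \cite{GSZ} that the blocks of the root systems $A_2$ and $A_3$, $$\eta^{-1}\vartheta(z_1)\vartheta(z_2)\vartheta(z_1+z_2) \qquad \text{and} \qquad \eta^{-3}\prod_{1 \le i<i' \le 4}\vartheta(z_i-z_{i'}),$$ are holomorphic Jacobi forms of weights $1$ and $3/2$.

Suppose that \eqref{block} is holomorphic. Its constant term is zero and $\Lambda'/\Lambda$ has no nonzero isotropic element, so it is a Jacobi cusp form. Its \textbf{Gritsenko lift} (\cite{G}, Theorem 3.1) is then a cusp form of weight $k$ for $\Gamma$ with leading coefficient $\phi_1=\phi$.

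\section{A family of rational elliptic surfaces}

Let $E$ be an elliptic curve with two general points $Q,P$. After putting $(E,P)$ in Tate normal form we can write \begin{equation}\label{W} E: \; Y^2 + a_1XY + a_2CY = X^3 + a_2X^2, \qquad a_1 = (1+\mu)B-A-\mu C, \quad a_2 = \mu AB, \end{equation} $$P = (0,0), \qquad Q = (AB,A^2B), \qquad R := -P-Q = (-\mu AC,-\mu A^2C).$$ Indeed $A$ is the slope of the chord $PQ$, the equations $X(Q)=AB$ and $a_2 = \mu AB$ define $B$ and $\mu$, and the formula for $a_1$ says that $Q \in E$. So $(\mu,[A:B:C])$ are birational coordinates on the moduli space of triples $(E,Q,P)$. The function $\mu$ does not change when $Q$ is replaced by $-Q$. Exchanging $Q$ and $R$ is the map \begin{equation}\label{swap} (\mu,A,B,C) \longmapsto (-B/C,\,A,\,-\mu C,\,C). \end{equation}

Fix a general $\mu$. A \textbf{test curve} of type I is a general line in the plane $[A:B:C]$. A test curve of type II or III is a general line through $$p_1 = [0:1:1] \qquad \text{or} \qquad p_2 = [\mu(1+\mu):-\mu:1],$$ respectively. The curves of each type sweep out a dense subset of the moduli space. Over a test curve, \eqref{W} is an elliptic surface. We say that a fiber has symbol $(n;a,b)$ if it is of type $I_n$ and $Q,P$ meet the components $a,b \in \Z/n\Z$, for one of the two cyclic numberings.

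\begin{lem}\label{fibers} The surface over a test curve is semistable, its Hodge bundle has degree one, and $Q,P,R$ are disjoint from the zero section. The fibers in which $Q$ or $P$ misses the identity component are listed below. The orders of the discriminant at the other fibers add up to $\nu$.
$$\begin{array}{|c|l|c|c|c|c|} \hline
\text{Type} & \text{Symbols} & \nu & h(Q) & h(P) & h(R) \\ \hline
\mathrm{I} & (3;1,1),\ (3;-1,1),\ (2;0,1) & 4 & 2/3 & 1/6 & 5/6 \\
\mathrm{II} & (4;1,1),\ (3;-1,1),\ (2;0,1) & 3 & 7/12 & 1/12 & 1/2 \\
\mathrm{III} & (3;1,1),\ (3;-1,1),\ (2;0,1),\ (2;1,0) & 2 & 1/6 & 1/6 & 1/3 \\ \hline
\end{array}$$ \end{lem}

The last three columns record the numbers $h = 2-\sum i(n-i)/n$, where the section meets component $0 \le i<n$ of a fiber $I_n$. These are Shioda's heights \cite{Sh}. (For elliptic surfaces with integral sections of small height, compare Elkies \cite{E}.)

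\begin{proof} The discriminant of \eqref{W} is $(\mu AB)^3C^2\Psi$, with the quartic $$\Psi = a_1^3(C-a_1) - a_2(8a_1^2-36a_1C+27C^2) - 16a_2^2.$$ Only finitely many points of the plane give cuspidal cubics, because the map to $[a_1:a_2:C] \in \mathbb{P}(1,2,1)$ is finite. The cubics at $p_1$ and $p_2$ are nodal. So all singular fibers over a test curve are multiplicative and the equation is minimal. The degrees of the coefficients and of the coordinates of $Q,P,R$ now give the first sentence.

The quartic $\Psi$ is not identically zero on any of the lines $A=0$, $B=0$, $C=0$. General points of these lines therefore give fibers $I_3$, $I_3$, $I_2$, with the node at $(0,0)$. The sections through the node are $P,Q,R$ on the first line, $P,Q$ on the second, and $P,R$ on the third. This yields the symbols $(3;1,1)$, $(3;-1,1)$ and $(2;0,1)$.

Away from $ABC=0$ the point $P$ is nonsingular. The partial derivatives of \eqref{W} at $Q$ are $$AB\,\big(A+(1+\mu)B\big) \qquad \text{and} \qquad -A^2B\,\big(A+(2+\mu)B+\mu C\big),$$ so there $Q$ is singular only at $p_2$. These two derivatives are local coordinates at $p_2$. Up to a unit, the discriminant is the critical value of the equation near the node, and its lowest term is a nondegenerate quadratic form in those coordinates. Hence a general line through $p_2$ has a fiber $(2;1,0)$ there.

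Finally $\Psi$ has linear term $(1+\mu)(A-B+C)$ at $p_1$, so a general line through $p_1$ has a fiber $I_4$. The function $2Y+a_1X+a_2C$ has a simple zero along both $P$ and $Q$ there, so these meet the components $\pm 1$. Since $R$ also passes through the node, they meet the same one. \end{proof}

Choose a basis $v_1,v_2$ of $\Lambda$ and put $N_i = N(v_i)$ and $N_\pm = N(v_2 \pm v_1)$. We identify $(\tau,xv_1+yv_2)$ with the triple $(\C/(\Z\tau+\Z),x,y)$. Write $$2N(xv_1+yv_2) = b_1x^2+b_2y^2+b_3(x+y)^2, \qquad h = \tfrac12\big(b_1h(Q)+b_2h(P)+b_3h(R)\big).$$ The $b_i$ are integers of the same parity. In types I, II and III we obtain, respectively, $$h = \frac{4N_1+N_2}{6}, \qquad h = \frac{8N_1+2N_2-N_+}{12}, \qquad h = \frac{N_1+N_2}{6}.$$ For a nonzero Jacobi form $\phi = \sum a(n,r)q^n\e(\langle r,z\rangle)$ of index $jN$, the \textbf{order function} of \cite{GSZ} is $$\ord(\phi,\xi) = \min\{n+\langle r,\xi\rangle+jN(\xi) : \; a(n,r) \ne 0\}, \qquad \xi \in \Lambda \otimes \mathbb{R}.$$ It is even and $\Lambda$-periodic.

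\begin{lem}\label{valence} Fix a type of test curve. Every nonzero Jacobi form $\phi$ of weight $k$ and index $jN$ satisfies \begin{equation}\label{val} k+jh \; \ge \; \nu \ord(\phi,0) + \sum_{(n;a,b)} n \ord\Big(\phi,\frac{av_1+bv_2}{n}\Big). \end{equation} Suppose that two such forms satisfy the same lower bounds for the terms on the right, and that these bounds add up to $k+jh$. Then their quotient is constant on a general test curve. \end{lem}
\begin{proof} The function $\theta = \vartheta/\eta^3$ has weight $-1$, and $\ord(\theta,\xi) = -\xi(1-\xi)/2$ for $0 \le \xi \le 1$. The quotient $$g = \phi(\tau,xv_1+yv_2)\cdot\big(\theta(x)^{b_1}\theta(y)^{b_2}\theta(x+y)^{b_3}\big)^{-j}$$ is elliptic in $x$ and $y$ and has weight $k' = k+j(b_1+b_2+b_3)$. On a general test curve it defines a nonzero section of the $k'$-th power of the Hodge bundle. This section is holomorphic at the smooth fibers because $Q,P,R$ avoid the zero section.

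At a fiber $(n;a,b)$, the Tate uniformization shows that $q$, $\e(x)$ and $\e(y)$ have valuations $n$, $a$ and $b$. The valuation of each theta factor is that of its leading term, again because the sections avoid zero. Thus $g$ vanishes to order at least $$n\ord\Big(\phi,\frac{av_1+bv_2}{n}\Big) + \frac j2 \sum_{t=1}^3 b_t\,\frac{i_t(n-i_t)}{n},$$ where $i_1,i_2,i_3 \in [0,n)$ represent $a,b,a+b$. Over all singular fibers, the second terms add up to $j(b_1+b_2+b_3)-jh$. The divisor of $g$ has degree $k'$, which gives \eqref{val}. In the situation of the last claim the lower bounds account for the entire divisor, so the two sections are proportional. \end{proof}

\section{The twenty exceptional discriminants}

In this section we prove Theorem \ref{T1}. The upper bounds come from Table 1 and the lower bounds from Table 2.

\medskip
\textbf{Upper bounds.} We first estimate the terms of \eqref{val} for a leading coefficient.

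\begin{lem}\label{orders} Let $G$ have order at least $m$ and leading coefficient $\phi = \phi_j$. For $v \in \Lambda$ and $n \ge 1$, $$n\ord(\phi,v/n) \ge \begin{cases} m & \text{if } n \mid N(v), \\ m-j/3 & \text{if } n=3 \text{ and } N(v) \equiv 2 \ (\mathrm{mod}\ 3), \\ m/n & \text{in every case.} \end{cases}$$ \end{lem}
\begin{proof} Apply $\ord_\sigma G \ge m$ to the terms with $l=j$, taking $\sigma = (n,v,N(v)/n)$, $(3,v,(N(v)+1)/3)$ and $(n^2,nv,N(v))$, respectively. \end{proof}

Given a basis and a type of test curve, apply the first available case of Lemma \ref{orders} to each symbol in Lemma \ref{fibers}. The bounds add up to $\beta m-\gamma j$ for certain rational numbers $\beta,\gamma$. Put $\alpha = \nu-h-\gamma$. For example, take $D=47$, the basis $(1,\omega)$ and type I. Then $(N_1,N_2,N_+,N_-) = (1,12,14,12)$ and $h=8/3$. The three bounds are $m-j/3$, $m$ and $m$, so $\alpha=1$ and $\beta=3$.

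Table 1 lists the cases we need. For $D \le 71$ we use $\Lambda = \mathcal{O}_K$ with basis $(1,\omega)$, except that the second entry for $D=24$ uses $(1,\omega-1)$. For $D=95$ and $119$ we use the forms $4x^2+xy+6y^2$ and $4x^2+3xy+8y^2$. These lie in the principal genus since they represent a square prime to $D$.

\begin{table}[ht]
\caption{Test curves}
$\begin{array}{|c|c|c|c|c||c|c|c|c|c|} \hline
D & \text{Type} & N_1,N_2,N_+,N_- & \alpha & \beta & D & \text{Type} & N_1,N_2,N_+,N_- & \alpha & \beta \\ \hline
3 & \mathrm{I} & 1,1,3,1 & 19/6 & 11/6 & 31 & \mathrm{I} & 1,8,10,8 & 5/3 & 7/3 \\
4 & \mathrm{I} & 1,1,2,2 & 5/2 & 5/2 & 35 & \mathrm{I} & 1,9,11,9 & 3/2 & 5/2 \\
7 & \mathrm{I} & 1,2,4,2 & 8/3 & 7/3 & 39 & \mathrm{I} & 1,10,12,10 & 5/3 & 7/3 \\
8 & \mathrm{I} & 1,2,3,3 & 3 & 3 & 47 & \mathrm{I} & 1,12,14,12 & 1 & 3 \\
11 & \mathrm{I} & 1,3,5,3 & 5/2 & 5/2 & 40 & \mathrm{I} & 1,10,11,11 & 1 & 3 \\
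15 & \mathrm{I} & 1,4,6,4 & 8/3 & 7/3 & 56 & \mathrm{I} & 1,14,15,15 & 1 & 3 \\
20 & \mathrm{I} & 1,5,6,6 & 5/2 & 5/2 & 55 & \mathrm{II} & 1,14,16,14 & 1 & 3 \\
23 & \mathrm{I} & 1,6,8,6 & 2 & 3 & 71 & \mathrm{II} & 1,18,20,18 & 1 & 3 \\
19 & \mathrm{I} & 1,5,7,5 & 13/6 & 11/6 & 95 & \mathrm{III} & 4,6,11,9 & 0 & 4 \\
24 & \mathrm{I} & 1,6,7,7 & 7/3 & 5/3 & 119 & \mathrm{III} & 4,8,15,9 & 0 & 4 \\
24 & \mathrm{I} & 1,7,6,10 & 13/6 & 11/6 & & & & & \\ \hline
\end{array}$
\end{table}

\begin{prop}\label{slope} Fix a basis and a type of test curve for which $\alpha \ge 0$. \\
(i) Every nonzero form of weight $k$ and order at least $m \ge 1$ satisfies $k \ge (\alpha+\beta)m$. \\
(ii) Suppose that $\alpha>0$ and $\alpha+\beta=4$. Then every nonzero form of weight $4m$ and order at least $m$ has leading coefficient $\phi_m$. The quotient of two such coefficients is constant on a general test curve. \end{prop}
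\begin{proof} Let $G$ be a form as in (i). The exchange of $\tau$ and $w$ is a reflection in $\mathrm{O}^+(L)$, so it normalizes $\Gamma$ and preserves orders. Let $j,j' \ge m$ be the indices of the leading coefficients of $G(\tau,z,w)$ and $G(w,z,\tau)$. The product of these two forms has weight $2k$, order at least $2m$, and a leading coefficient $\phi$ of index $j+j'$. It is symmetric in $\tau$ and $w$, so $\ord(\phi,0) \ge j+j'$. Lemmas \ref{valence} and \ref{orders} yield $$2k \ge \alpha(j+j') + 2\beta m.$$ This proves (i), and under the hypotheses of (ii) it forces $j=j'=m$. The bounds of Lemma \ref{orders} for $\phi_m$, together with $\ord(\phi_m,0) \ge m$, then add up to $(\nu+\beta-\gamma)m = 4m+mh$. So the last part of Lemma \ref{valence} applies. \end{proof}

\textbf{Lower bounds.} Take $\Lambda = \mathcal{O}_K$ and $z = x+y\omega$. If $a^2+(a+e)^2+n_1^2+\dots+n_6^2 = 2c$ with all $n_i>0$, then $$[a;n_1,\dots,n_6] := \vartheta(x-ay)\,\vartheta(x+(a+e)y)\prod_{i=1}^6\vartheta(n_iy)$$ is a theta block \eqref{block} of weight four. Its lift is a canonical form on $\widetilde{X}$. (Canonical forms were first constructed from such lifts by Gritsenko \cite{G}.)

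\begin{table}[ht]
\caption{Theta blocks of weight four}
$\begin{array}{|c|l||c|l|} \hline
D & \text{Block} & D & \text{Blocks} \\ \hline
19 & [0;1,1,1,1,1,2] & 40 & [0;1,1,1,2,2,3],\ [2;1,1,1,1,2,2] \\
24 & [0;1,1,1,1,2,2] & 55 & [1;1,1,2,2,2,3],\ [2;1,1,1,2,2,2] \\
31 & [0;1,1,1,2,2,2] & 56 & [0;1,1,2,2,3,3],\ [2;1,1,1,2,2,3] \\
35 & [0;1,1,1,1,2,3] & 71 & [0;1,1,2,2,3,4],\ [2;1,1,2,2,2,3] \\
39 & [1;1,1,1,2,2,2] & 95 & [0;1,1,1,2,2,6],\ [0;1,2,2,2,3,5],\ [2;1,1,2,2,3,4] \\
47 & [0;1,1,2,2,2,3] & 119 & [2;1,1,1,2,2,6],\ [2;1,2,2,2,3,5],\ [3;1,1,2,2,3,4] \\ \hline
\end{array}$
\end{table}

\begin{lem}\label{lower} If Table 2 lists $d$ blocks for $D$ then $\kappa(X_D) \ge d-1$. \end{lem}
\begin{proof} The quotient of two listed blocks depends on $x$ if their values of $a$ differ. If the values agree then it is a nonconstant function of $(\tau,y)$ alone. Hence the $d-1$ quotients by the first block are algebraically independent. They are the restrictions to $s=0$ of the corresponding quotients of lifts, which must therefore also be independent. \end{proof}

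\begin{proof}[Proof of Theorem \ref{T1}] For the discriminants in (i), Table 1 gives $\alpha+\beta \ge 5$. These $X_D$ are uniruled by Proposition \ref{slope}(i) and Lemma \ref{sections}(iii). For the other twelve we have $\alpha+\beta=4$, so $X_D$ is not of general type by Lemma \ref{sections}(ii). Together with Lemma \ref{lower}, this proves (iv) and the lower bounds in (ii) and (iii).

In cases (ii) and (iii) we have $\alpha>0$. By Proposition \ref{slope}(ii), the map $G \mapsto \phi_m$ is an injective homomorphism on the canonical ring. It identifies the field of quotients of pluricanonical forms of equal degree with a field $\mathcal{F}$ of rational functions on the boundary divisor $s=0$. We view these as rational functions of $(E,Q,P)$. The transcendence degree of $\mathcal{F}$ is $\kappa(X_D)$, and each element of $\mathcal{F}$ is constant on general test curves.

If the test curves have type I, it follows that $\mathcal{F} \subseteq \C(\mu)$. This settles $D=40,56$.

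For the discriminants in (ii) we also use the basis $(1,\omega-1)$. For odd $D$ this only exchanges $N_+$ and $N_-$, which does not affect $\alpha$ or $\beta$. For $D=24$ it is the second entry in Table 1. The change of basis replaces $(Q,P)$ by $(-R,P)$, so \eqref{swap} gives $\mathcal{F} \subseteq \C(B/C)$. Therefore $\mathcal{F} \subseteq \C(\mu) \cap \C(B/C) = \C$.

For $D=55,71$ the test curves are lines through $p_1$, so $$\mathcal{F} \subseteq \C\big(\mu,\,(B-C)/A\big).$$ The basis $(-1,\omega-1)$ has the same norms $N_1,N_2,N_\pm$ and replaces $(Q,P)$ by $(R,P)$. By \eqref{swap} we also have $$\mathcal{F} \subseteq \C\big(B/C,\,(1+\mu)C/A\big).$$ If $\mathcal{F}$ had transcendence degree two, then $B/C$ would be algebraic over $\mathcal{F}$ and hence over the first field. But $B/C$ is not constant on a general line through $p_1$. So $\kappa(X_D) \le 1$. \end{proof}

\begin{rem} For $D=95,119$ we have $\alpha=0$, so the inequality does not control the index of the leading coefficient. This is why the argument leaves two possible values. \end{rem}

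\section{The remaining discriminants}

We now prove Theorem \ref{T2}. We construct a cusp form of weight three for each $D \notin \mathcal{S}$, and then show that this form overcomes the singularities.

\medskip
\textbf{Cusp forms of weight three.} We use theta blocks of type $3A_2$ and $3A_1 \oplus A_3$ (see \cite{GSZ,DW}).

\begin{lem}\label{reps} There is a nonzero cusp form of weight three if $D$ has either of the following representations in nonnegative integers: \\
(a) $D = u_1^2+u_2^2+3(t_1^2+t_2^2+b^2)$, with $t_1t_2b \ne 0$, $t_i \equiv u_i \ (\mathrm{mod}\ 2)$ and $t_i \ne u_i$; \\
(b) $D = t^2+2n^2+2S$, with $n \ne 0$ and $S \in \{20,35,59\}$. \end{lem}
\begin{proof} Recall that $4N(x+y\omega) = (2x+ey)^2+Dy^2$. The $A_2$ block $$\Theta(u,t) = \eta^{-1}\vartheta(t)\,\vartheta\Big(\frac{u+t}{2}\Big)\vartheta\Big(\frac{u-t}{2}\Big)$$ has index $(u^2+3t^2)/4$. In case (a) we have $b \equiv e$ mod $2$, and we take $$\phi = \Theta(2x+ey,by)\,\Theta(u_1y,t_1y)\,\Theta(u_2y,t_2y).$$ In case (b) we have $t \equiv e$ mod $2$ and $S = \sum_{i<i'}(d_i-d_{i'})^2$, where $(d_i)$ is $(0,1,2,3)$, $(0,1,2,4)$ or $(0,1,3,5)$. We take $$\phi = \vartheta\Big(x+\frac{e+t}{2}y\Big)\vartheta\Big(x+\frac{e-t}{2}y\Big)\vartheta(ny)\cdot\eta^{-3}\prod_{i<i'}\vartheta\big((d_i-d_{i'})y\big).$$ In both cases $\phi$ is a nonzero holomorphic block \eqref{block} with $k=3$, and its lift is the required form. \end{proof}

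\begin{lem}\label{weight3} If $D \notin \mathcal{S}$ then there is a nonzero cusp form of weight three. \end{lem}
\begin{proof} We use the following consequences of the three-square theorem, for $T>0$. If $T \equiv 3$ mod $8$ then $T$ is a sum of three odd squares. If $T \equiv 6$ mod $8$ then $T = p^2+p'^2+r^2$ with $p,p'$ odd and $r \equiv 2$ mod $4$. If moreover $T \equiv 14$ mod $16$ then $p \neq p'$, since $2p^2+r^2 \equiv 6$ mod $16$. In each of three cases we choose $u_1,u_2$ and look for a representation (a).

\emph{Case 1: $D \equiv 3$ mod $8$ or $D \equiv 4$ mod $16$.} Put $(u_1,u_2) = (1,3)$, $(1,5)$ or $(3,9)$ according as $D \equiv 1,2$ or $0$ mod $3$. Then $T = (D-u_1^2-u_2^2)/3$ is congruent to $3$ mod $8$ if $D$ is odd, and to $14$ mod $16$ if $D$ is even. Suppose $T>0$. If a representation of $T$ contains two different odd squares, then one of their two orderings gives $t_1 \ne u_1$ and $t_2 \ne u_2$. Otherwise $T = 3p^2$, and we may take $t_1=t_2=b=p$ unless $p \in \{u_1,u_2\}$. For $p=3,5,9$ we use $27 = 25+1+1$, $75 = 49+25+1$ and $243 = 225+9+9$ instead. What remains is $T \le 0$, or $T=3$ and $u_1=1$, that is, $$D = 3,4,11,19,20,35 \quad \text{and} \quad D = 51,84.$$

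\emph{Case 2: $D \equiv 8$ mod $16$.} For $D \equiv 8,24,40,56,72,88$ mod $96$ put $$(u_1,u_2) = (4,4),\ (0,12),\ (0,8),\ (4,8),\ (0,0),\ (0,4),$$ respectively. Then $D-u_1^2-u_2^2 = 12T$ with $T \equiv 6$ mod $8$. If $T>0$ we take $(t_1,t_2,b) = (2p,2p',2r)$. Here $t_i \neq u_i$ since $4 \mid u_i$ and $4 \nmid t_i$. What remains is $$D = 8,24,40,56 \quad \text{and} \quad D = 120.$$

\emph{Case 3: $D \equiv 7$ mod $8$.} Choose $u_1$ from $\{1,5\}$ if $D \equiv 2$ mod $3$, and from $\{3,9\}$ otherwise, so that $D' = D-u_1^2 \equiv 14$ mod $16$. Suppose there is a $u_2 \equiv 2$ mod $4$ with $u_2^2 < D' \le 4u_2^2$ which is divisible by $3$ exactly when $D$ is. Then $T = (D'-u_2^2)/3$ is congruent to $14$ mod $16$ and $0<T \le u_2^2$. So $r<u_2$ and we take $t_2 = r$. For $t_1$ we take one of $p,p'$ which is different from $u_1$, and for $b$ the other.

If $3 \nmid D$ then $D' \equiv 46$ mod $48$, and $u_2 = 10,14,22,26,\dots$ cover all $D'>100$. If $3 \mid D$ then $D' \equiv 30$ mod $48$, and $u_2 = 6,18,30,\dots$ cover $36<D' \le 144$ and $D'>324$. The fundamental discriminants which remain are $$D = 7,15,23,31,39,47,55,71,95,119 \quad \text{and} \quad D = 79,103,111,127,183,231,255,303,327,399.$$

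The first lists in the three cases together form $\mathcal{S}$. The other thirteen discriminants have representations (b):
$$\begin{array}{|c|ccccccccccccc|} \hline
D & 51 & 79 & 84 & 103 & 111 & 120 & 127 & 183 & 231 & 255 & 303 & 327 & 399 \\ \hline
t & 3 & 1 & 6 & 5 & 3 & 0 & 7 & 9 & 9 & 3 & 15 & 15 & 9 \\
n & 1 & 2 & 2 & 2 & 4 & 5 & 2 & 4 & 4 & 8 & 2 & 4 & 10 \\
S & 20 & 35 & 20 & 35 & 35 & 35 & 35 & 35 & 59 & 59 & 35 & 35 & 59 \\ \hline
\end{array}$$
\end{proof}

\textbf{Extension over the singularities.} We use Tai's criterion \cite{T} in the following form. Let $H \subset \mathrm{GL}_4(\C)$ be finite and let $f\,(dz_1 \cdots dz_4)^m$ be a holomorphic $H$-invariant germ. For $g \in H$ choose eigencoordinates with eigenvalues $\e(a_i)$, $0 \le a_i<1$, and put $\mathrm{age}(g) = \sum a_i$. Let $\mathrm{val}_g(f)$ be the least degree of a monomial of $f$ when $z_i$ has degree $a_i$. Then the form extends to a resolution of $\C^4/H$ provided that \begin{equation}\label{tai} \mathrm{val}_g(f) \ge m\,(1-\mathrm{age}(g)) \quad \text{for all } g \ne 1. \end{equation} (Tai reduces to cyclic groups, for which this is a computation on a toric resolution.) Only elements of age less than one impose a condition.

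\begin{lem}\label{extend} Suppose $D \ne 3,4,8,24$. Let $F$ be a cusp form of weight three and let $G$ be a modular form of weight $m$. Then $F^mG\,(dZ)^m$ is holomorphic on $\widetilde{X}$. \end{lem}
\begin{proof} Take the toroidal compactification for a regular admissible fan. It is locally a finite quotient of a smooth chart, and our form is holomorphic on each chart because $F$ is a cusp form. We check \eqref{tai} at the three kinds of points. Note that $-1 \notin \Gamma$ since $D>4$.

\emph{Interior points.} Let $g \in \Gamma$, $g \neq 1$, fix a point of $\mathbf{H}_2$. Choose $\varepsilon = \pm 1$ such that $\varepsilon g$ acts on the corresponding isotropic line by $\e(-a)$ with $0 \le a<1/2$. Since $\det g = 1$, the other eigenvalues of $\varepsilon g$ on $L \otimes \C$ are $\e(a)$, $\e(\pm a')$ and $\e(\pm a'')$ with $0 \le a',a'' \le 1/2$. The eigenvalues on the tangent space are $\e(a \pm a')$ and $\e(a \pm a'')$. The first pair contributes $2a$ to the age if $a' \le a$, and $2a+1$ otherwise. The same holds for the second pair.

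Suppose $\mathrm{age}(g)<1$. Then $a',a'' \le a<1/4$, so all eigenvalues of $\varepsilon g$ have positive real part. The only cyclotomic polynomials of degree at most six with this property are $\Phi_1$ and $\Phi_6$. Hence $a=1/6$ and $\mathrm{age}(g) = 2/3$, and $\det(1+\varepsilon g) \in \{27,36,48\}$. If $\varepsilon=-1$ then $1+\varepsilon g$ maps $L'$ into $L$, so $D$ divides this determinant. We have excluded those $D$. Therefore $\varepsilon=1$, and the transformation law of $F$ gives $\mathrm{val}_g(F) \equiv -3a \equiv 1/2$ mod $1$. It follows that $\mathrm{val}_g(F^mG) \ge m/2$, which exceeds the required $m/3$.

\emph{One-dimensional cusps.} The only rotations of $\Lambda$ are $\pm 1$, and $-1$ acts nontrivially on $\Lambda'/\Lambda$. So the stabilizer of the cusp is the Jacobi group $\mathrm{SL}_2(\Z) \ltimes \Lambda^2$ acting on $(\tau,z,s)$, after dividing out the translations in $w$. Let $g \ne 1$ fix a point with $s=0$, and let $\e(-a)$, $0 \le a<1$, be its factor of automorphy there. Its eigenvalues are $\e(2a),\e(a),\e(a)$ and, in the direction of $s$, some $\e(b)$ with $0 \le b<1$.

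Translations in $z$ have no fixed points, so $\e(a)$ has order $2,3,4$ or $6$. The age is at least one unless $a=1/6$, in which case it is $2/3+b$. As before $\mathrm{val}_g(F) \ge 1/2$. Since $dw$ is a multiple of $ds/s$, the function to be tested is $f = F^mG/s^m$. We find $\mathrm{val}_g(f) \ge m(1/2-b) > m(1-\mathrm{age}(g))$.

\emph{The zero-dimensional cusp.} Here the singularities are canonical, by an argument of Ma (\cite{Ma}, Appendix) which we recall in this simple case. Modulo the translations by $M$, the stabilizer of the cusp acts through elements $g \in \mathrm{SO}(M)$, as automorphisms of the torus $M \otimes \C^\times$. Suppose $g \neq 1$ fixes a point in the orbit of a regular cone. It permutes the rays of that cone, and a cycle of length $l$ contributes at least $(l-1)/2$ to the age. On the tangent space to the orbit, $g$ acts through the quotient of $M$ by the span of the rays. This representation is rational, so its eigenvalues different from $1$ contribute $1/2$ each on average. Altogether $\mathrm{age}(g) \ge \frac12\mathrm{rank}(g-1)$. This is at least one because $\det g = 1$. \end{proof}

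\begin{proof}[Proof of Theorem \ref{T2}] Let $D \notin \mathcal{S}$. Lemma \ref{weight3} provides a nonzero cusp form $F$ of weight three. By Lemma \ref{extend}, multiplication by $F^m$ embeds the modular forms of weight $m$ into $H^0(\widetilde{X},m\mathcal{K})$. As $m$ runs through the multiples of $k_0$, the dimension of the former space grows like a positive multiple of $m^4$. Hence $\kappa(X_D) = 4$. \end{proof}

\begin{cor} The following are equivalent: $X_D$ is of general type; $\mathrm{SU}(2,2;\mathcal{O}_K)$ has a nonzero cusp form of weight three; $D \notin \mathcal{S}$. \end{cor}
\begin{proof} For $D \in \mathcal{S}$, Proposition \ref{slope}(i) and Table 1 show that every nonzero cusp form has weight at least four. The rest follows from Lemma \ref{weight3} and the two theorems. \end{proof}

\begin{thebibliography}{99}
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
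\bibitem{DK1} T. Dern and A. Krieg, \emph{Graded rings of Hermitian modular forms of degree 2}, Manuscripta Math. 110 (2003).
\bibitem{DK2} T. Dern and A. Krieg, \emph{The graded ring of Hermitian modular forms of degree 2 over $\mathbb{Q}(\sqrt{-2})$}, J. Number Theory 107 (2004).
\bibitem{DW} M. Dittmann and H. Wang, \emph{Theta blocks related to root systems}, arXiv:2006.12967.
\bibitem{E} N. Elkies, \emph{Points of low height on elliptic curves and surfaces I}, in: Algorithmic Number Theory (ANTS VII), Springer, 2006.
\bibitem{F} E. Freitag, \emph{Siegelsche Modulfunktionen}, Springer, 1983.
\bibitem{G} V. Gritsenko, \emph{Modular forms and moduli spaces of abelian and K3 surfaces}, St. Petersburg Math. J. 6 (1995).
\bibitem{GH} V. Gritsenko and K. Hulek, \emph{Uniruledness of orthogonal modular varieties}, J. Algebraic Geom. 23 (2014).
\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007).
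\bibitem{GSZ} V. Gritsenko, N.-P. Skoruppa and D. Zagier, \emph{Theta blocks}, arXiv:1907.00188.
\bibitem{HM1} S. Horinaga and Y. Maeda, \emph{On the singularities and the Kodaira dimension of unitary Shimura varieties}, arXiv:2609.18146.
\bibitem{HM2} S. Horinaga and Y. Maeda, \emph{The Kodaira dimension of modular varieties of tube type}, arXiv:2611.41633.
\bibitem{IW} T. Ibukiyama and B. Williams, \emph{Hermitian modular forms and algebraic modular forms on $\mathrm{SO}(6)$}, arXiv:2505.23497.
\bibitem{KRW} A. Krieg, M. Raum and A. Wernz, \emph{The maximal discrete extension of the Hermitian modular group}, arXiv:1910.12466.
\bibitem{Ma} S. Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018).
\bibitem{N} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem{Sh} T. Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990).
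\bibitem{T} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).
\bibitem{WW} H. Wang and B. Williams, \emph{Graded rings of Hermitian modular forms with singularities}, arXiv:2106.15985.
\bibitem{W} B. Williams, \emph{Two graded rings of Hermitian modular forms}, arXiv:2001.04154.
\end{thebibliography}

\end{document}
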